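\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\ep}{\varepsilon}
\newcommand{\Diff}{\mathrm{Diff}^{1+\alpha}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\sloppy

\title{Random actions on surfaces and the Burnside problem for groups of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hurtado, Kocsard and Rodr\'iguez-Hertz proved that a finitely generated group of area-preserving diffeomorphisms of the sphere is finite if its elements have bounded order. We remove the assumption on the area: on any compact surface, a finitely generated group of $C^{1+\alpha}$ diffeomorphisms of bounded exponent is finite. The main step is to produce an invariant probability measure, which we do by means of random walks on the group. We also prove that, in any dimension, such a group is amenable if it preserves a probability measure. Thus free Burnside groups of large odd exponent have no faithful volume-preserving $C^{1+\alpha}$ action on a closed manifold.
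\end{abstract}

\section{Introduction}

\subsection{Context}

A group is \emph{periodic} if all its elements have finite order. It has \emph{exponent} $N$ if $g^N=1$ for all its elements $g$, and \emph{bounded exponent} if this holds for some $N\geq1$. By theorems of Burnside and Schur, a finitely generated periodic subgroup of $\mathrm{GL}_d(\C)$ is finite. For abstract groups this fails, even with bounded exponent, by the work of Novikov and Adian. The question of what happens for groups acting on a compact manifold is attributed to Ghys and to Farb and Shalen; see \cite{Fi}, \cite{HKR} and the recent note \cite{Se}.

On the circle, finiteness follows from H\"older's theorem. Guelman and Liousse \cite{GL1}, \cite{GL2} proved that a finitely generated periodic group of homeomorphisms of a compact orientable surface is finite if the surface is neither the sphere nor the torus, and also on the torus if the group preserves a probability measure. On the sphere, the main known result is the following.

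\begin{theorem}\label{HKR}\cite{HKR}
A finitely generated group of area-preserving $C^\infty$ diffeomorphisms of $\Sp$ which has bounded exponent is finite.
\end{theorem}

Without an invariant area, finiteness is known for groups of diffeomorphisms of $\Sp$ which have a finite orbit or have bounded orders including an even one \cite{GL2}, and for $2$-groups of homeomorphisms of bounded exponent \cite{Co}. In higher dimension, see \cite{RS} for certain symplectic $4$-manifolds. To our knowledge, it was not known whether a free Burnside group of large odd exponent can act faithfully by diffeomorphisms on the sphere.

One difficulty is that these groups are not amenable, so that an action has no obvious reason to preserve a measure. In dimension one, the absence of an invariant measure forces the group to contain a free subgroup. This is due to Margulis \cite{Mar} for the circle, and to Malicet and Militon \cite{MM} for locally monotonic actions on compact subsets of the line. The idea of \cite{MM}, which builds on \cite{Mal}, is that a long random word then sends most of the space into a few very small sets. These sets can be kept away from the places where other words fail to contract, and one plays ping-pong. In this article we carry this idea to surfaces, where a random word may contract only one of the two directions.

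\subsection{Main theorem}

We fix $\alpha\in(0,1)$. Our main result solves the bounded Burnside problem for diffeomorphisms of surfaces.

\begin{theorem}\label{main}
Let $S$ be a compact connected surface. Every finitely generated subgroup of $\Diff(S)$ of bounded exponent is finite.
\end{theorem}

\begin{remark}
The bound on the exponent and the differentiability are both used in the proof. We do not settle the problem for periodic groups of unbounded exponent, nor for homeomorphisms.
\end{remark}

\subsection{Applications}

\subsubsection*{Groups of diffeomorphisms of the sphere}

On the sphere, finite generation can be dropped.

\begin{corollary}
Every subgroup of $\Diff(\Sp)$ of bounded exponent is finite and conjugate to a subgroup of $\mathrm{O}(3)$.
\end{corollary}

\begin{proof}
A finite group of diffeomorphisms preserves a H\"older Riemannian metric, so it is conjugate into $\mathrm{O}(3)$ by uniformization. If it has exponent $N$, its order is thus at most $\max(120,4N)$. By Theorem \ref{main}, this bound holds for all finitely generated subgroups of a group of exponent $N$, hence for the group itself.
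\end{proof}

\subsubsection*{Free Burnside groups}

Let $B(m,N)$ be the largest group of exponent $N$ on $m$ generators. By Theorem \ref{main}, each of its $C^{1+\alpha}$ actions on a compact surface has finite image. Random words also give information in higher dimension.

\begin{theorem}\label{higher}
Let $M$ be a closed connected manifold and let $G$ be a finitely generated subgroup of $\Diff(M)$ of bounded exponent. If $G$ preserves a probability measure, then $G$ is amenable.
\end{theorem}

We do not know whether $G$ is finite in this situation. However, Adian \cite{Ad} proved that $B(m,N)$ is not amenable for $m\geq2$ and odd $N\geq665$, which gives the following.

\begin{corollary}
For $m\geq 2$ and odd $N\geq665$, the group $B(m,N)$ has no faithful $C^{1+\alpha}$ action preserving a probability measure on a closed connected manifold of any dimension. In particular it has no faithful volume-preserving or symplectic action of this regularity.
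\end{corollary}

\subsection{The invariant measure argument}

The core of the article is the following proposition.

\begin{proposition}\label{invariant}
Let $S$ be the sphere or the torus. Let $G$ be a finitely generated subgroup of $\Diff(S)$ of bounded exponent, which acts trivially on the homology of $S$. Then $G$ preserves a probability measure.
\end{proposition}

This measure may be singular, so Theorem \ref{HKR} does not apply to it. We use the next statement instead.

\begin{proposition}\label{sphere}
Let $G$ be a finitely generated group of orientation-preserving $C^{1+\alpha}$ diffeomorphisms of $\Sp$, of bounded exponent. If $G$ preserves a probability measure, then $G$ is finite.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Lifting to the orientation cover, we can assume that $S$ is orientable. By \cite{GL2}, we can assume that it is the sphere or the torus. The action of $G$ on homology has finite image by Schur's theorem. Its kernel is therefore finitely generated, and preserves a probability measure by Proposition \ref{invariant}. This kernel is finite by \cite{GL1} on the torus and by Proposition \ref{sphere} on the sphere.
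\end{proof}

\subsection{Outline of the proof}

Suppose that $G$ has exponent $N$ and no invariant measure. We will find two words $a$, $b$ and a point at which $(b\circ a)^N$ has Jacobian less than $1$.

\begin{enumerate}
\item Every ergodic stationary measure has one negative and one zero Lyapunov exponent. Hence, at any given point, a random word of length $n$ contracts the area exponentially and expands very little, except with exponentially small probability (Section \ref{contraction}).

\item If the $2N$ factors of $(b\circ a)^N$ were independent, we would be done. The difficulty is that, when $a$ is used for the second time, the current point depends on $a$. We therefore follow a large set of points. The part of the image of $b$ where $a$ behaves badly is an exponentially small proportion of that image, so it is enough that our set keeps a larger proportion.

\item For this, the neutral direction must not be contracted. We start from points where no element of $G$ contracts both directions, and we prove that the number of well separated points then decreases slowly enough (Section \ref{repeat}).
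\end{enumerate}

Proposition \ref{sphere} is proved in Section \ref{linear}. We regard the invariant measure as the curvature of a line bundle, and obtain from it a faithful projective representation of $G$ of dimension $2$. Theorem \ref{higher} is proved in Section \ref{complements}.

\section{Preliminaries}

In this section:
\begin{itemize}
\item $M$ is a closed connected manifold, embedded in some $\R^D$ and endowed with the induced Riemannian distance $d$, which is comparable to $|x-y|$;
\item $G$ is a nontrivial finitely generated subgroup of $\Diff(M)$;
\item $\Sigma$ is a finite symmetric generating set of $G$ containing the identity.
\end{itemize}
We view $Dg(x)$ as a $D\times D$ matrix vanishing on the normal space at $x$. We write $\Jac g(x)$ for the absolute value of the Jacobian. Throughout the article, ``$n$ large'' refers to a threshold which may depend on the parameters already fixed, but not on words or points.

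\subsection{Words and distortion}

A word $u=(s_1,\dots,s_m)$ in $\Sigma^m$ acts as $s_m\circ\cdots\circ s_1$. We set $u[i,j]=s_j\circ\cdots\circ s_{i+1}$ and
$$E(u,x)=\max_{0\leq i\leq j\leq m}\big\|Du[i,j]\big(u[0,i](x)\big)\big\|.$$

\begin{lemma}\label{distortion}
Let $\ep>0$ and let $n$ be large. Let $u$ be a word of length at most $2n$ such that $E(u,x)\leq e^{\ep n}$. If $d(x,y)\leq e^{-5\ep n/\alpha}$, then
$$E(u,y)\leq2e^{\ep n},\qquad \|Du(y)-Du(x)\|\leq e^{4\ep n}d(x,y)^\alpha,\qquad \Jac u(y)\leq2\Jac u(x).$$
\end{lemma}

\begin{proof}
Let $H$ be a H\"older constant for the maps $Ds$ and $\log\Jac s$, $s\in\Sigma$. Set $B_l(y)=Ds_l(u[0,l-1](y))$. We show by induction on $k$ that, for every $y$ in the ball, the products $B_j(y)\cdots B_{i+1}(y)$ with $j\leq k$ have norm at most $2e^{\ep n}$.

Assume this for $k-1$. Integrating along a geodesic from $x$ to $y$, we get
\begin{equation}\label{orbit}
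d\big(u[0,l](x),u[0,l](y)\big)\leq2e^{\ep n}d(x,y)\qquad(l\leq k-1).
\end{equation}
For $j\leq k$, the difference $B_j(y)\cdots B_{i+1}(y)-B_j(x)\cdots B_{i+1}(x)$ equals
$$\sum_{l=i+1}^jB_j(x)\cdots B_{l+1}(x)\,\big(B_l(y)-B_l(x)\big)\,B_{l-1}(y)\cdots B_{i+1}(y).$$
Its norm is at most $4nHe^{2\ep n}(2e^{\ep n}d(x,y))^\alpha\leq e^{4\ep n}d(x,y)^\alpha\leq1$. This completes the induction and proves the first two estimates. By (\ref{orbit}), the logarithms of the two Jacobians differ by at most $2nH(2e^{\ep n}d(x,y))^\alpha$, which tends to $0$.
\end{proof}

\subsection{Random walk}

The letters of a \emph{random word} are independent and uniformly distributed in $\Sigma$. If $G$ acts continuously on a compact metric space $Y$, a probability measure $\nu$ on $Y$ is \emph{stationary} if $\nu=|\Sigma|^{-1}\sum_ss_*\nu$. Stationary measures form a nonempty compact convex set, whose extreme points are the ergodic ones. We recall a standard large deviation estimate.

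\begin{lemma}\label{LD}
Let $\varphi:\Sigma\times Y\to\R$ be continuous. Assume that $|\Sigma|^{-1}\sum_s\int\varphi(s,\cdot)\,d\nu<a$ for every ergodic stationary measure $\nu$. Then there are $C,c>0$ such that, for all $y$ and $n$, a random word $u=(s_1,\dots,s_n)$ satisfies
$$S_n(y):=\sum_{k=1}^n\varphi\big(s_k,u[0,k-1](y)\big)\leq an$$
with probability at least $1-Ce^{-cn}$.
\end{lemma}

\begin{proof}
The assumption extends to all stationary measures. There is $m$ such that $\sup_y\E S_m(y)<am$: otherwise, Ces\`aro averages of distributions of the walk would accumulate on a stationary measure violating the assumption. Since $S_m$ is bounded, $\sup_y\E e^{t(S_m(y)-am)}<1$ for some small $t>0$. We conclude by the Markov property and Markov's inequality.
\end{proof}

An ergodic stationary measure $\nu$ on $M$ has Lyapunov exponents $\lambda_1\geq\cdots\geq\lambda_{\dim M}$. They are the almost sure exponential growth rates of the singular values of $Du(x)$ on $T_xM$, for $u$ random and $x$ of law $\nu$. We need two classical theorems. The first one plays the role of the entropy argument of \cite{Mal} and \cite{MM}.

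\begin{theorem}\label{IP}\cite{Ba}, \cite{Cr}, \cite{AV}
An ergodic stationary measure on $M$ whose Lyapunov exponents are all nonnegative is $G$-invariant.
\end{theorem}

\begin{theorem}\label{Katok}\cite[Main Lemma]{Ka}
Let $F$ be a $C^{1+\alpha}$ diffeomorphism of a closed manifold, with an ergodic invariant probability measure which has no zero Lyapunov exponent. Then every neighborhood of the support of this measure contains a hyperbolic periodic orbit of $F$.
\end{theorem}

\section{Contraction of the area}\label{contraction}

In this section and the next, $M=S$ and $G$ are as in Proposition \ref{invariant}, and $G$ has exponent $N$. We assume, for a contradiction, that $G$ preserves no probability measure. Here we prove the following proposition.

\begin{proposition}\label{good}
There exists $\kappa>0$ with the following property. Say that a word $u$ of length $n$ is \emph{$\ep$-good at $y$} if
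$$E(u,y)\leq e^{\ep n}\qquad\text{and}\qquad\Jac u(y)\leq e^{-\kappa n}.$$
For every $\ep$ in $(0,\alpha\kappa/20]$ there is $c(\ep)>0$ such that, for $n$ large and every $x$ in $S$, with probability at least $1-e^{-c(\ep)n}$, a random word of length $n$ is $\ep$-good at all the points $y$ such that $|y-x|\leq e^{-\kappa n/4}$.
\end{proposition}

We begin with the Lyapunov exponents. As in \cite{HKR}, hyperbolic measures are excluded by Katok's theorem.

\begin{lemma}\label{exponents}
Every ergodic stationary measure $\nu$ on $S$ satisfies $\lambda_2<0=\lambda_1$.
\end{lemma}

\begin{proof}
Theorem \ref{IP} gives $\lambda_2<0$. Suppose that $\lambda_1\neq0$. Let $h$ be a smooth diffeomorphism of $\Sp$ with a horseshoe $\Lambda$ conjugate to the shift on $\Sigma^\Z$.

Each $s\in\Sigma$ is joined to the identity by an isotopy which is $C^{1+\alpha}$ in time and space. Indeed, one can interpolate along geodesics between $s$ and a $C^1$-close smooth diffeomorphism, and the latter is smoothly isotopic to the identity because it acts trivially on the homology of the sphere or the torus. Using these isotopies and bump functions on $\Sp$, we get a $C^{1+\alpha}$ diffeomorphism
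$$F(p,x)=(h(p),f_p(x))$$
of $\Sp\times S$ such that $f_p=s$ near the part of $\Lambda$ whose zeroth symbol is $s$.

The natural extension of the random walk started from $\nu$ is an ergodic $F$-invariant measure on $\Lambda\times S$. Its exponents are $\lambda_1$, $\lambda_2$ and those of $h$, so none is zero. By Theorem \ref{Katok}, $F$ has a hyperbolic periodic orbit in the region where $f_p$ is locally constant and belongs to $\Sigma$. The second coordinate of a point of this orbit is a hyperbolic fixed point of an element of $G$. This is impossible for an element of finite order.
\end{proof}

\begin{proof}[Proof of Proposition \ref{good}]
The average of $\log\Jac s(x)$ with respect to an ergodic stationary measure is $\lambda_1+\lambda_2<0$. This average is a continuous affine function of the stationary measure, so its maximum is negative. We call this maximum $-2\kappa$. By Lemma \ref{LD}, $\Jac u(x)\leq e^{-3\kappa n/2}$ except with exponentially small probability, uniformly in $x$.

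Next, let $Y$ be the projectivized tangent bundle and let $\varphi(s,[w])=\log(|Ds\,w|/|w|)$. The average of $\varphi$ with respect to an ergodic stationary measure on $Y$ is at most the top exponent of its projection to $S$, which is $0$. Apply Lemma \ref{LD} with $a=\ep/4$ to the two vectors of an orthonormal basis. At any given point, a random word of length $m$ has a derivative of norm at most $\sqrt2e^{\ep m/4}$, except with probability $2Ce^{-cm}$.

Choose $\theta>0$ such that all words of length at most $\theta n$ have derivatives of norm at most $e^{\ep n/2}$. The subword $u[i,j]$ is independent of the point $u[0,i](x)$. A union bound over the subwords longer than $\theta n$ thus shows that $E(u,x)\leq e^{\ep n/2}$, except with exponentially small probability.

Finally $5\ep/(2\alpha)\leq\kappa/8$. Hence Lemma \ref{distortion}, applied with $\ep/2$, covers all the points $y$ of the statement.
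\end{proof}

\section{Repeating a random word}\label{repeat}

The goal is now to complete the proof of Proposition \ref{invariant}. We keep the assumptions and notation of Section \ref{contraction}.

\subsection{Points which cannot be contracted}

The following points are analogous to the non-expandable points of \cite{DKN}.

\begin{lemma}\label{noncontr}
There is a point $x_0$ of $S$ such that $\|Dg(x_0)\|\geq1$ for every $g$ in $G$.
\end{lemma}

\begin{proof}
Otherwise, by compactness, there are $q<1$ and $\rho>0$ such that, for every $x$, some $g_x\in G$ satisfies $\|Dg_x\|\leq q$ on the Riemannian ball $B(x,\rho)$. Choose any $y_0$ and set $y_{k+1}=g_{y_k}(y_k)$. Then $g_{y_k}$ sends $B(y_k,\rho)$ into $B(y_{k+1},q\rho)$. Take $j<k$ with $d(y_j,y_k)<(1-q)\rho$. The element $g_{y_{k-1}}\circ\cdots\circ g_{y_j}$ sends $B(y_j,\rho)$ into itself, with a derivative of norm at most $q$. So it has infinite order, a contradiction.
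\end{proof}

\subsection{Separated sets}

Fix $n$ and set $r=e^{-\kappa n/4}$. A subset of $S$ is \emph{separated} if $|p-q|>r$ for any two of its distinct points.

\begin{definition}
For $\ep>0$ and a word $u$ of length $n$, we set
\begin{align*}
K_\ep&=\{x\in S\ |\ \|Dg(x)\|\geq e^{-\ep n}\text{ for all }g\in G\},\\
L_\ep(u)&=\{u(x)\ |\ x\in K_\ep\text{ and $u$ is $\ep$-good at }x\}.
\end{align*}
\end{definition}

The set $L_\ep(u)$ replaces the finite set of small balls of \cite{MM}. The next lemma says that a good word loses few of its points.

\begin{lemma}\label{transport}
Let $0<2\ep\leq\ep'\leq\alpha\kappa/20$ and let $n$ be large. Let $u$, $v$ be words of length $n$, and let $A$ be a separated subset of $L_\ep(u)$ such that $v$ is $\ep'$-good at every point of $A$. Then $v(A)$ is contained in $L_{\ep'}(v)$, and it contains a separated set of cardinality at least $e^{-28\ep'n/\alpha}|A|$.
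\end{lemma}

\begin{proof}
For $p\in A$, write $p=u(x_p)$, where $x_p\in K_\ep$ and $u$ is $\ep$-good at $x_p$. For every $g\in G$,
$$\|Dg(p)\|\geq\frac{\|D(g\circ u)(x_p)\|}{\|Du(x_p)\|}\geq e^{-2\ep n}.$$
So $p\in K_{\ep'}$, which proves the inclusion.

Let $\rho=e^{-11\ep'n/\alpha}$. We can cover $S$ by $O(\rho^{-2})$ sets of diameter at most $\rho$. Hence there is $A'\subset A$, with $|A'|\geq e^{-23\ep'n/\alpha}|A|$, such that the points $x_p$, $p\in A'$, are within distance $\rho$ of each other. We claim that
\begin{equation}\label{sep}
|v(p)-v(q)|\geq re^{-2\ep'n}\qquad\text{for all distinct }p,q\in A'.
\end{equation}
This will prove the lemma. Indeed, a ball of radius $r$ then contains $O(e^{4\ep'n})$ points of $v(A')$, so a maximal separated subset of $v(A')$ has at least $e^{-5\ep'n}|A'|$ points.

Fix $p$ and $q$. Let $\sigma=\|Du(x_p)\|$, so that $e^{-\ep n}\leq\sigma\leq e^{\ep n}$. Take normal coordinates $(t_1,t_2)$ at $x_p$ whose axes are the singular directions of $Du(x_p)$, the first one being the most expanded. Let $U$ and $V$ be the expressions of $u$ and $v\circ u$ in these coordinates, as maps from the square $|t_1|,|t_2|\leq2\rho$ to $\R^D$. Apply Lemma \ref{distortion}, with $2\ep'$ in place of $\ep$, to $u$ and to the word $u$ followed by $v$. On the square, we get
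\begin{equation}\label{C1}
\|DU-DU(0)\|\leq e^{-2\ep'n},\qquad\|DV-DV(0)\|\leq e^{-2\ep'n},\qquad\Jac U\leq4e^{-\kappa n}.
\end{equation}
Moreover $\|Dv\|\leq2e^{2\ep'n}$ on the image of $U$.

We have $\partial_1U(0)=\sigma f$ for a unit vector $f$. The vector $\partial_2U(0)$ is orthogonal to $f$ and has norm at most $e^{(\ep-\kappa)n}$. Hence $|\partial_2V(0)|\leq e^{(\ep+\ep'-\kappa)n}$. On the other hand $\|DV(0)\|\geq e^{-\ep n}$, because $x_p\in K_\ep$. Therefore
\begin{equation}\label{neutral}
|\partial_1V(0)|\geq\tfrac12e^{-\ep n}.
\end{equation}

Consider the function $\Phi=\langle U,f\rangle$. By (\ref{C1}), $\partial_1\Phi\geq\sigma/2\geq|\partial_2\Phi|$ on the square. So the level curve of $\Phi$ through $x_q$ is a graph $t_1=h(t_2)$ with $|h'|\leq1$. It joins $x_q$, inside the square, to a point $z=(z_1,0)$. Along this arc, the tangent vector $w=(h',1)$ satisfies $DU\,w\perp f$, so that
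$$\Jac U=|\partial_1U\wedge DU\,w|\geq\partial_1\Phi\cdot|DU\,w|.$$
Thus $|DU\,w|\leq8e^{(\ep-\kappa)n}$, and the images of the arc under $U$ and under $V$ both have length at most $e^{-\kappa n/2}$.

Since $|p-q|>r$, it follows that $|U(z)-U(0)|\geq r/2$, and so $|z_1|\geq re^{-\ep n}/4$. By (\ref{C1}) and (\ref{neutral}),
$$|V(z)-V(0)|\geq\tfrac14e^{-\ep n}|z_1|\geq\tfrac1{16}re^{-\ep'n}.$$
Hence $|v(p)-v(q)|\geq\frac1{16}re^{-\ep'n}-e^{-\kappa n/2}$, which gives (\ref{sep}).
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{invariant}]
Let $m_\ep(n)$ be the largest cardinality of a separated subset of a set $L_\ep(u)$, over all words $u$ of length $n$. For $n$ large we have $m_\ep(n)\geq1$, by Lemma \ref{noncontr} and Proposition \ref{good}. We also have $m_\ep(n)=O(r^{-2})$. So
$$\gamma(\ep)=\limsup_{n\to+\infty}\frac1n\log m_\ep(n)$$
is a bounded nondecreasing function of $\ep$. Let $\gamma_0$ be its limit at $0$, and let $B=29/\alpha$.

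Set $\ep_{2N}=\alpha\kappa/20$. For $j=2N-1,\dots,0$ in turn, choose $\ep_j>0$ so small that
\begin{equation}\label{choice}
2\ep_j\leq\ep_{j+1}\qquad\text{and}\qquad\gamma(\ep_j)-\gamma_0+(2B+2)\ep_j\leq c(\ep_{j+1}).
\end{equation}
There are arbitrarily large $n$ such that
$$m_{\ep_0}(n)\geq e^{(\gamma_0-\ep_0)n}\qquad\text{and}\qquad m_{\ep_j}(n)\leq e^{(\gamma(\ep_j)+\ep_j)n}\quad\text{for all }j.$$
Fix such an $n$. Choose a word $v_0$ and a separated set $A_0\subset L_{\ep_0}(v_0)$ of cardinality $m_{\ep_0}(n)$. Let $a$ and $b$ be independent random words of length $n$. For $1\leq j\leq2N$, let $v_j=a$ if $j$ is odd and $v_j=b$ if $j$ is even.

For $j<2N$, let $F_j$ be a maximal separated subset of $L_{\ep_j}(v_j)$, chosen as a function of $v_j$ alone. The closed balls of radius $r$ centered on $F_j$ cover $L_{\ep_j}(v_j)$. Call one of them \emph{bad} if it contains a point where $v_{j+1}$ is not $\ep_{j+1}$-good. The word $v_{j+1}$ is independent of $v_j$. By Proposition \ref{good}, the expected number of bad balls is at most $e^{-c(\ep_{j+1})n}m_{\ep_j}(n)$. By Markov's inequality and (\ref{choice}), we can fix $a$ and $b$ so that, for every $j<2N$, the number of bad balls is at most
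\begin{equation}\label{bad}
4Ne^{(\gamma_0-2B\ep_j-\ep_j)n}.
\end{equation}

We now construct separated sets $A_j\subset L_{\ep_j}(v_j)$ such that
\begin{equation}\label{size}
|A_j|\geq e^{(\gamma_0-2B\ep_j)n}.
\end{equation}
This holds for $A_0$. Suppose that $A_j$ is constructed. A ball of radius $r$ contains a bounded number of points of $A_j$. By (\ref{bad}) and (\ref{size}), as $n$ is large, $v_{j+1}$ is $\ep_{j+1}$-good at half of the points of $A_j$ at least. Lemma \ref{transport}, applied to these points, gives a separated set $A_{j+1}\subset L_{\ep_{j+1}}(v_{j+1})$ among their images, with $|A_{j+1}|\geq e^{-B\ep_{j+1}n}|A_j|$. Since $2\ep_j\leq\ep_{j+1}$, it satisfies (\ref{size}).

In particular $A_{2N}$ is not empty. Going backward, we find points $p_j\in A_j$ such that $p_{j+1}=v_{j+1}(p_j)$ and $\Jac v_{j+1}(p_j)\leq e^{-\kappa n}$. Therefore
$$\Jac\,(b\circ a)^N(p_0)\leq e^{-2N\kappa n}<1.$$
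This contradicts $(b\circ a)^N=\id$.
\end{proof}

\section{Groups preserving a measure on the sphere}\label{linear}

In this section we prove Proposition \ref{sphere}. We associate to the invariant measure an infinite-dimensional space with a Hermitian form having exactly two positive squares. For a measure supported on finitely many points, the analogous construction is the Hermitian form on twisted cohomology of Deligne and Mostow \cite{DM} and Thurston \cite{Th}.

\subsection{A linear statement}

Let $Z$ be a complex vector space with a Hermitian form $Q$, possibly degenerate. The \emph{index} of $Q$ is the supremum of the dimensions of positive definite subspaces. We assume that it is a finite number $k$.

Let $T$ be an isometry of $Q$ such that $T^N$ is a scalar of modulus one. Then $Z$ is the direct sum of the eigenspaces of $T$, which are pairwise $Q$-orthogonal. The \emph{positive spectrum} of $T$ is the list of its eigenvalues, each repeated as many times as the index of $Q$ on its eigenspace. It has $k$ entries. An equivariant form-preserving linear map between two spaces of the same index does not change the positive spectrum: the index of each eigenspace can only increase, and their sum is fixed.

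We will use the following theorem.

\begin{theorem}\label{OST}\cite{OST}
Let $H$ be a separable Hilbert space, let $\Pi$ be an orthogonal projection of finite rank $k$, and let $Q(v,w)=\langle(2\Pi-\id)v,w\rangle$. A uniformly bounded group of isometries of $Q$ preserves a positive definite subspace of dimension $k$.
\end{theorem}

\begin{proposition}\label{finitedim}
Let $\Gamma$ be a countable group acting linearly on $Z$ by isometries of $Q$. Assume that the $N$-th power of each element acts as a scalar of modulus one. Then there is a representation $\pi:\Gamma\to\mathrm{GL}_k(\C)$ such that the spectrum of $\pi(T)$ is the positive spectrum of $T$, and such that $\pi(T)$ is scalar whenever $T$ acts as a scalar.
\end{proposition}

\begin{proof}
We argue by induction on $k$, the case $k=0$ being empty. Let $P$ be a positive definite subspace of dimension $k$, and let $\Pi$ be the $Q$-orthogonal projection onto $P$. We can replace $Z$ by the span of $\Gamma P$. Since $Q\leq0$ on $\ker\Pi$, the formula
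\begin{equation}\label{norm}
\|v\|^2=2Q(\Pi v,\Pi v)-Q(v,v)
\end{equation}
defines a Hilbert seminorm for which $Q$ is continuous. Each $T\in\Gamma$ is bounded, because $\Pi T$ is given by finitely many linear forms $Q(\cdot,T^{-1}e)$ with $e\in P$. Passing to the separated completion, we get a space $H$ as in Theorem \ref{OST}. If $\Gamma$ is uniformly bounded on $H$, this theorem gives $\pi$.

Otherwise, take $T_n\in\Gamma$ with $\|T_n\|\to+\infty$. Let $\hat H$ be a Hilbert ultrapower of $H$. It carries a nondegenerate form $Q$ of index $k$, and $\Gamma$ acts on it. We write $R^\sharp$ for the $Q$-adjoint of an operator $R$. Let $R_0$ be the operator of norm $1$ on $\hat H$ defined by the sequence $T_n/\|T_n\|$. By (\ref{norm}), $T_n$ has norm at most $1$ on $\ker(\Pi T_n)$, so $R_0$ has rank at most $k$. The operator $R_0^\sharp$ is defined by the sequence $T_n^{-1}/\|T_n\|$.

Let $\mathcal J$ be the set of finite products of $R_0$, $R_0^\sharp$ and elements of $\Gamma$ in which $R_0$ or $R_0^\sharp$ occurs. It is stable under $\sharp$. Each of its elements is defined by a sequence $t_nS_n$ with $S_n\in\Gamma$ and $t_n\to0$, so its $N$-th power is zero. As in the proof of Levitzki's theorem on semigroups of nilpotent matrices, choose a nonzero $R\in\mathcal J$ of minimal rank.

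Suppose that $R^\sharp TR\neq0$ and $RT'R^\sharp\neq0$ for some $T,T'\in\Gamma$. By minimality, $R^\sharp T$ maps the image of $R$ bijectively onto the image of $R^\sharp$, and $RT'$ maps the latter bijectively onto the image of $R$. Then $RT'R^\sharp T$ is not nilpotent, a contradiction. Exchanging $R$ and $R^\sharp$ if necessary, we thus have $R^\sharp TR=0$ for all $T\in\Gamma$.

This means that the span $V$ of the $\Gamma$-translates of the image of $R$ is totally isotropic. So $1\leq\dim V\leq k$. In each eigenspace of an element $T$, passing to $V^\perp/V$ lowers the index by the dimension of the corresponding eigenspace of $T|_V$. Hence the positive spectrum of $T$ consists of its spectrum on $V$ and its positive spectrum on $V^\perp/V$. We take for $\pi$ the direct sum of $V$ and of the representation given by the induction hypothesis for $V^\perp/V$.
\end{proof}

\subsection{The Hermitian form of a measure}

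We identify $\Sp$ with $\C\mathrm P^1$, with its round area form $\omega_0$ of total mass $1$. Let $L=\mathcal O(3)$, with its $\mathrm{SU}(2)$-invariant Hermitian metric and its Chern connection $\nabla_0$. The curvature $F_0$ satisfies $\frac i{2\pi}F_0=3\omega_0$.

Let $\nu$ be a probability measure on $\Sp$ without atoms. Let $\psi$ be the solution of mean zero of
$$\frac i{2\pi}\partial\bar\partial\psi=3(\nu-\omega_0).$$
Near any point, $\psi$ is the sum of a smooth function and of $6\int_\Delta\log|z-w|\,d\nu(w)$, where $\Delta$ is a disc of arbitrarily small mass. So $\psi$ is bounded above and belongs to $W^{1,3/2}$. By Jensen's inequality, $e^{-t\psi}$ is integrable for every $t>0$. The unitary connection
$$\nabla=\nabla_0+\tfrac12(\bar\partial\psi-\partial\psi)$$
has a curvature $F$ with $\frac i{2\pi}F=3\nu$ in the sense of currents. Its two components are
\begin{equation}\label{components}
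\nabla^{1,0}=e^{\psi/2}\,\nabla_0^{1,0}\,e^{-\psi/2},\qquad\nabla^{0,1}=e^{-\psi/2}\,\bar\partial\,e^{\psi/2}.
\end{equation}

For $L$-valued $1$-forms, we set $Q(a,b)=i\int a\wedge\bar b$, using the metric of $L$. Thus
$$Q(a,b)=\langle a^{1,0},b^{1,0}\rangle_{L^2}-\langle a^{0,1},b^{0,1}\rangle_{L^2}.$$
Let $\mathcal T$ be the space of bounded sections of $L$ of class $W^{1,3/2}$. For $s\in\mathcal T$, the form $\nabla s$ has coefficients in $L^{3/2}$.

\begin{definition}
We denote by $Z_\nu$ the space of $L$-valued $1$-forms $a$ with coefficients in $L^3$ such that $Q(a,\nabla s)=0$ for every $s\in\mathcal T$. We denote by $P_\nu$ the space of forms $e^{-\psi/2}\eta$, where $\eta$ is a holomorphic $L$-valued $1$-form.
\end{definition}

Holomorphic $L$-valued $1$-forms are the sections of $\mathcal O(1)$, so $P_\nu$ has dimension $2$. The next lemma is a form of H\"ormander's $L^2$ estimate \cite{Ho}.

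\begin{lemma}\label{signature}
The space $P_\nu$ is a positive definite subspace of $Z_\nu$, and $Q$ has index $2$ on $Z_\nu$.
\end{lemma}

\begin{proof}
The forms in $P_\nu$ have type $(1,0)$ and coefficients in $L^3$. For $s\in\mathcal T$, the section $e^{-\psi/2}s$ is of class $W^{1,1}$. By (\ref{components}) and Stokes' formula,
$$Q(e^{-\psi/2}\eta,\nabla s)=i\int\eta\wedge\overline{\nabla_0^{1,0}(e^{-\psi/2}s)}=0.$$
This proves the first assertion.

Let $f$ be a smooth section of $L$ and let $s=e^{\psi/2}f$, which belongs to $\mathcal T$. We have $\nabla^{1,0}s=e^{\psi/2}\nabla_0^{1,0}f$ and $\nabla^{0,1}s=e^{\psi/2}(\bar\partial f+f\bar\partial\psi)$. We claim that
\begin{equation}\label{BK}
\|\nabla^{0,1}s\|_{L^2}\leq\|\nabla^{1,0}s\|_{L^2}.
\end{equation}
If $\nu$ is smooth, Stokes' formula gives
$$Q(\nabla s,\nabla s)=i\int|s|^2F=6\pi\int|s|^2d\nu\geq0,$$
which is (\ref{BK}). In general, average $\nu$ and $\psi$ over $\mathrm{SU}(2)$ with a smooth approximate identity. The resulting potentials are uniformly bounded above and converge to $\psi$ in $W^{1,3/2}$. Along a subsequence, they converge almost everywhere together with their differentials. We get (\ref{BK}) by Fatou's lemma on the left and dominated convergence on the right.

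Let $b$ be a square-integrable form of type $(1,0)$ which is orthogonal to all the forms $e^{\psi/2}\nabla_0^{1,0}f$. Then $e^{\psi/2}b$ is weakly holomorphic, so $b\in P_\nu$. Hence the forms $\nabla^{1,0}s$ above are dense in the $L^2$-orthogonal complement of $P_\nu$ among forms of type $(1,0)$.

Now let $a\in Z_\nu$ be $Q$-orthogonal to $P_\nu$, so that $a^{1,0}$ lies in this complement. For $s$ as above,
$$|\langle a^{1,0},\nabla^{1,0}s\rangle|=|\langle a^{0,1},\nabla^{0,1}s\rangle|\leq\|a^{0,1}\|_{L^2}\|\nabla^{1,0}s\|_{L^2}.$$
By density $\|a^{1,0}\|_{L^2}\leq\|a^{0,1}\|_{L^2}$, that is, $Q(a,a)\leq0$.
\end{proof}

\begin{lemma}\label{natural}
Every orientation-preserving $C^1$ diffeomorphism $g$ of $\Sp$ induces an isometry $T_g:Z_\nu\to Z_{g_*\nu}$, well defined up to a scalar of modulus one. Up to such scalars, $T_{gh}=T_gT_h$.
\end{lemma}

\begin{proof}
Let $\nabla'$ be the connection associated to $g_*\nu$. As $g$ has degree one, it lifts to a unitary bundle map $\hat g$ of $L$ of class $C^1$. The connections $\hat g^*\nabla'$ and $\nabla$ have the same curvature. So they differ by $i\beta$, where $\beta$ is a closed real $1$-form with coefficients in $L^{3/2}$. On the sphere, $\beta=d\phi$ with $\phi\in W^{1,3/2}$. Multiplying $\hat g$ by $e^{-i\phi}$, we get a unitary lift of $g$ which carries $\nabla$ to $\nabla'$.

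Lifts which are the product of a $C^1$ lift and of a function $e^{i\phi}$, $\phi\in W^{1,3/2}$, are stable under composition and inversion. They preserve $\mathcal T$, the forms with coefficients in $L^3$, and $Q$. So our lift maps $Z_\nu$ isometrically onto $Z_{g_*\nu}$. Two such lifts of $g$ carrying $\nabla$ to $\nabla'$ differ by a function with zero differential, hence by a constant. This gives the uniqueness and the composition rule.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{sphere}]
Let $\nu$ be an invariant probability measure. If $\nu$ has an atom, then $G$ has a finite orbit, so a subgroup of finite index fixes a point. By Bochner's linearization theorem, a diffeomorphism of finite order of a connected manifold which is tangent to the identity at a fixed point is trivial. So this subgroup embeds in $\mathrm{GL}_2(\R)$, and it is finite by Schur's theorem.

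Assume now that $\nu$ has no atoms. Choose an isometry $T_g$ of $Z_\nu$ for each $g\in G$, and let $\Gamma$ be the group that they generate. By Lemmas \ref{signature} and \ref{natural}, Proposition \ref{finitedim} applies with $k=2$. It gives a homomorphism
$$G\longrightarrow\mathrm{PGL}_2(\C),\qquad g\longmapsto[\pi(T_g)].$$
By Schur's theorem, it is enough to show that this homomorphism is injective.

Let $g\neq\id$. It preserves a H\"older Riemannian metric. By uniformization, there is an orientation-preserving $C^1$ diffeomorphism $h$ such that $R=hgh^{-1}$ is a rotation, of angle $\theta\in(0,2\pi)$. This rotation preserves $\nu'=h_*\nu$ and its potential. So a lift of $R$ to $\mathrm{SU}(2)$ acts on $L$ and preserves the connection associated to $\nu'$. Up to a scalar, it induces $T_R$. It preserves $P_{\nu'}$, on which it acts as on the sections of $\mathcal O(1)$, with eigenvalues $e^{\pm i\theta/2}$.

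By Lemma \ref{natural}, $T_g$ is conjugate to $T_R$ by an isometry, up to a scalar. Hence the two entries of its positive spectrum have ratio $e^{\pm i\theta}\neq1$. So $\pi(T_g)$ is not scalar.
\end{proof}

\section{Complements}\label{complements}

Here we prove Theorem \ref{higher}. The manifold $M$ has any dimension, $G$ has exponent $N$, and $\nu$ is a $G$-invariant probability measure. We can take $\nu$ ergodic for $G$. It is then also ergodic as a stationary measure.

\subsection{Vanishing of the exponents}

When the measure is invariant, repeating a random word creates no dependence between the word and the current point. The argument is an elementary case of the avalanche principle of Goldstein and Schlag \cite{GS}.

\begin{proposition}\label{zero}
All the Lyapunov exponents of $\nu$ are zero.
\end{proposition}

\begin{proof}
For $u$ random and $x$ independent of law $\nu$, the pairs $(u,x)$ and $(u^{-1},u(x))$ have the same law. So the smallest exponent is $-\lambda_1$. Suppose that $\lambda_1>0$. Its multiplicity $k$ is then less than $\dim M$, and $\delta=\lambda_1-\lambda_{k+1}$ is positive.

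Let $a$, $b$ be independent random words of length $n$, and let $v_1,\dots,v_{2N}$ be $a,b,\dots,a,b$. Let $x_0$ be an independent point of law $\nu$. Set $x_j=v_j(x_{j-1})$ and $A_j=\bigwedge^kDv_j(x_{j-1})$. As $\nu$ is invariant, each $x_j$ has law $\nu$ and is independent of $(a,b)$. Hence, with probability tending to $1$, for all $j$,
$$\|A_j\|=e^{(k\lambda_1+o(1))n},\qquad\|A_{j+1}A_j\|=e^{(2k\lambda_1+o(1))n},$$
and $\|A_j-P_j\|\leq e^{-\delta n/2}\|A_j\|$ for some linear map $P_j$ of rank one. For maps of rank one,
$$\|P_{2N}\cdots P_1\|=\prod_{j=1}^{2N}\|P_j\|\ \prod_{j=1}^{2N-1}\frac{\|P_{j+1}P_j\|}{\|P_{j+1}\|\,\|P_j\|},$$
and here each factor of the second product is $e^{o(n)}$. Replacing the $P_j$ by the $A_j$ makes an error $O\big(e^{-\delta n/2}\prod_j\|A_j\|\big)$, which is negligible. So $\|A_{2N}\cdots A_1\|=e^{(2Nk\lambda_1+o(1))n}$. This contradicts $(b\circ a)^N=\id$.
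\end{proof}

\subsection{Amenability}

We end with a pigeonhole argument, of the type used in \cite{HKR} to bound the growth of the group.

\begin{lemma}\label{Newman}
There is $\eta>0$, depending only on $N$, with the following property. Let $g\in G$. Suppose that, in some chart, $g=\id+h$ on the unit ball, where $|h|\leq\eta$ and $h$ is $\eta$-Lipschitz. Then $g=\id$.
\end{lemma}

\begin{proof}
Choose $\eta$ with $N\eta<1/2$ and $(1+\eta)^N\leq3/2$. If $|z|\leq1/2$, the points $g^i(z)$, $i\leq N$, stay in the unit ball, and
$$|h(g^{i+1}(z))-h(g^i(z))|\leq\eta|h(g^i(z))|\qquad(i<N).$$
So $|h(g^i(z))-h(z)|\leq|h(z)|/2$. Since $\sum_{i<N}h(g^i(z))=g^N(z)-z=0$, we get $h(z)=0$. Thus $g$ is the identity on an open set. As it has finite order and $M$ is connected, $g=\id$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
By Proposition \ref{zero}, there is a point $x$ with the following property. For every $\ep>0$ and $n$ large, with probability at least $1/2$, a random word $u$ of length $n$ satisfies $\|(Du[0,k](x))^{\pm1}\|\leq e^{\ep n/2}$ for all $k\leq n$, where inverses are taken on tangent spaces. Such a word satisfies $E(u,x)\leq e^{\ep n}$ and $E(u^{-1},u(x))\leq e^{\ep n}$.

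Let $\rho=e^{-7\ep n/\alpha}$ and $\tau=\rho e^{-2\ep n}$. Let $u$, $v$ be two such words with $|u(x)-v(x)|\leq\tau$ and $\|Du(x)-Dv(x)\|\leq\tau$, and let $g=v^{-1}\circ u$. Apply Lemma \ref{distortion} to $u$ at $x$, and to $v^{-1}$ at $v(x)$. It gives $d(g(x),x)=o(\rho)$ and, for $y$ in $B(x,\rho)$,
$$Dg(y)=Dv^{-1}(v(x))\,Dv(x)+O\big(e^{6\ep n}\rho^\alpha+e^{\ep n}\tau\big).$$
The first term is the projection onto $T_xM$, and the error tends to $0$. In normal coordinates at $x$, rescaled by $\rho$, Lemma \ref{Newman} thus applies for $n$ large. Hence $u=v$ in $G$.

The pairs $(u(x),Du(x))$ can be sorted into $e^{C\ep n}$ classes of diameter at most $\tau$, where $C$ depends only on $D$ and $\alpha$. So some element of $G$ is represented by a random word of length $n$ with probability at least $\frac12e^{-C\ep n}$. By symmetry, a random word of length $2n$ is trivial with probability at least $\frac14e^{-2C\ep n}$. As $\ep$ is arbitrary, the random walk has spectral radius $1$. By Kesten's criterion \cite{Ke}, $G$ is amenable.
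\end{proof}

\end{document}
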